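\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\av}{\mathrm{Av}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\frF}{\mathfrak{F}}
\newcommand{\frT}{\mathfrak{T}}
\newcommand{\past}{\mathrm{past}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{The dynamical exponent of three-dimensional sandpile avalanches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Add a grain at the origin to the stationary Abelian sandpile on $\Z^3$, and topple unstable vertices in parallel. We prove that an avalanche of radius $r$ lasts $r^{\beta+o(1)}$ steps, where $\beta$ is the growth exponent of loop-erased random walk, and that the duration has tail $t^{-1/\beta+o(1)}$. The main step is to show that the number of waves in an avalanche has finite moments of all orders. It follows also that a vertex $x$ topples with probability $|x|^{-1+o(1)}$, and that the moments of the avalanche size in a box obey finite-size scaling. The proof rests on a new convex order inequality for toppling numbers, valid on every finite graph.
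\end{abstract}

\tableofcontents

\section{Introduction}

Bak, Tang and Wiesenfeld \cite{BTW} proposed the sandpile as a system whose avalanches follow power laws in space and in time, without any tuning of parameters. The link between space and time is the dynamical exponent $z$, for which an avalanche of radius $r$ lasts about $r^z$ steps. Majumdar and Dhar \cite{MD} predicted that $z$ is the dimension of a path in the uniform spanning tree. The purpose of this paper is to prove this prediction in three dimensions.

A \textbf{sandpile} on $V\subset\Z^3$ is a map $\eta:V\to\{0,1,\dots\}$. A vertex with at least six grains is \textbf{unstable}, and it \textbf{topples} by passing one grain to each neighbour. Grains leaving $V$ disappear. Let $\nu_L$ be the stationary law, on $V(L)=[-L,L]^3\cap\Z^3$, of the chain that adds a grain at a random vertex and then stabilizes \cite{Dhar}. Let $\nu$ be the weak limit of $\nu_L$ \cite{AJ}. We sample $\eta$ from one of these measures, add a grain at the origin $o$, and at each time step topple every unstable vertex once. The number of steps needed is the \textbf{duration} $T$. Writing $u(x)$ for the number of topplings at $x$, we set
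\[
\av=\{x:u(x)\ge1\},\qquad R=\max_{x\in\av}|x|,\qquad S=\sum_xu(x),\qquad N=u(o).
\]

An avalanche splits into $N$ \textbf{waves}, and a typical wave is described by a spanning forest \cite{IKP}. Járai and Redig \cite{JR} used this to show that avalanches on $\Z^d$ are finite for $d\ge3$. Bhupatiraju, Hanson and Járai \cite{BHJ} derived inequalities for the exponents in all dimensions, and singled out the dependence between waves as the obstacle to sharper results. For $d\ge4$ the last wave already has the right power law, and the exponents of $R$ and $S$ were found by Hutchcroft \cite{Hut} and by Hutchcroft and Sousi \cite{HS}. For $d=2$, finiteness of avalanches was recently proved by Bou-Rabee \cite{BR}. For $d=3$ the last wave is too rarely large, and one has to exclude the possibility that large waves come in large groups.

Our first result concerns the duration. Let $\beta\in(1,5/3]$ be the growth exponent of loop-erased random walk in $\Z^3$ \cite{Shi}. Numerically, $\beta\approx1.624$ \cite{Wil10}.

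\begin{thm}\label{thm:duration}\ \\
(i) We have $\nu(T>t)=t^{-1/\beta+o(1)}$ as $t\to\infty$.\\
(ii) For each $\varepsilon>0$ there is $c>0$ such that, for all large $r$,
\[
\nu\big(r^{\beta-\varepsilon}\le T\le r^{\beta+\varepsilon},\ \ r^{3-\varepsilon}\le|\av|\le S\le r^{3+\varepsilon}\,\big|\,R>r\big)\ge1-r^{-c}.
\]
\end{thm}

Thus $z=\beta$. See \cite{LU,KLGP} for simulations and scaling arguments in three dimensions. Most of the work goes into our second result, which concerns the number of waves.

\begin{thm}\label{thm:waves}
For every $q<\infty$ we have $\sup_L\E_{\nu_L}N^q<\infty$ and $\E_\nu N^q<\infty$.
\end{thm}

Our last set of results concerns the spatial exponents.

\begin{thm}\label{thm:space}\ \\
(i) For every $q\ge0$ we have $\E_\nu[u(x)^q;\,x\in\av]=|x|^{-1+o(1)}$. In particular, $\nu(x\in\av)=|x|^{-1+o(1)}$.\\
(ii) We have $\nu(R>r)=r^{-1+o(1)}$, and both $\nu(|\av|>t)$ and $\nu(S>t)$ are $t^{-1/3+o(1)}$.\\
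(iii) For every $q\ge1$ we have $\E_{\nu_L}S^q=L^{3q-1+o(1)}$.
\end{thm}

By part (i), the exponent $\theta$ in $\nu(x\in\av)\approx|x|^{-1-\theta}$ vanishes, whereas a positive value was expected in \cite{BHJ}. Part (iii) is finite-size scaling of the moments, which simulations suggest fails in two dimensions \cite{TDS}. Table \ref{tab} collects the exponents.

The exponents in part (ii) were announced by Li, Liu and Shiraishi \cite{LLS}, who also determine the tail exponents of the forest component that describes a wave. Their lower bounds for the sandpile identify the law of that component with the law of the \emph{first} wave. By \eqref{e:wave} below, the forest measure counts \emph{all} waves, so we do not believe that this identification holds as stated. We do not use it. Theorem \ref{thm:waves} supplies the passage from waves to avalanches, at the price of the $o(1)$ terms. We do not obtain bounds up to constants, and our method does not determine the exponents in $d=2$.

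\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c||c|c|c|c|c|c}
 & $\theta$ & tail of $R$ & tail of $|\av|$ & tail of $S$ & tail of $T$ & $z$\\ \hline\hline
\cite{BHJ} & $[0,1)$ & $[1/6,2)$ & $[1/18,2/3)$ & $[1/19,2/3)$ & & \\ \hline
this paper & $0$ & $1$ & $1/3$ & $1/3$ & $1/\beta$ & $\beta$
\end{tabular}
\caption{Avalanche exponents on $\Z^3$.}\label{tab}
\end{table}

To prove Theorem \ref{thm:waves}, we sample a uniform spanning forest and force every vertex outside a set $Z$ to topple exactly when its parent does. Theorem \ref{thm:compare} shows that this makes toppling numbers larger in the convex order. We take $Z$ random, with density slightly above $1/|x|$ at $x$. This is dense enough that the random walk in the resulting network still escapes from $o$. It is also sparse enough that the toppling numbers are exactly harmonic at all but a few of the vertices this walk can reach. Hence, if $o$ topples many times, a neighbour of $o$ falls behind, and the avalanche ends.

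\medskip\noindent\textbf{Organization of the paper.} Section \ref{sec:back} contains background. The comparison inequality is proved in Section \ref{sec:compare}. Sections \ref{sec:exit} and \ref{sec:forks} study the random network, and Section \ref{sec:waves} completes the proof of Theorem \ref{thm:waves}. Theorems \ref{thm:duration} and \ref{thm:space} are proved in Section \ref{sec:duration}.

\medskip\noindent\textbf{A note on constants.} We write $c,C$ for positive constants whose value may vary. They may depend on fixed parameters such as $\gamma,n,\varepsilon$, but not on length scales or positions. An event holds \textbf{with overwhelming probability} (w.o.p.) if it fails with probability $O(L^{-A})$ for every $A$.

\section{Definitions and background}\label{sec:back}

We write $B(x,r)$ for the Euclidean ball in $\Z^3$, and $B(r)=B(o,r)$. For $D\subset\Z^3$, let $g_D(x,y)$ be $1/6$ times the expected number of visits to $y$ by simple random walk started at $x$ and killed outside $D$. Thus $g_D(x,y)\le C/(1+|x-y|)$. We abbreviate $g_L=g_{V(L)}$.

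\subsection{Forests, waves and burning}

A \textbf{forest} on a finite set $D$ assigns to each site of $D$ a neighbour, its \textbf{parent}, without creating a cycle. Vertices outside $D$ are \textbf{roots}. The \textbf{branch} of $x$ is the path of parents from $x$ to a root, and $\past(v)$ is the set of sites whose branch contains $v$. Let $\mu_L$ and $\mu_{L,o}$ be the uniform measures on forests on $V(L)$ and on $V(L)\setminus\{o\}$. Under $\mu_{L,o}$, let $\frT_o$ be the tree rooted at $o$. We regard the complement of $V(L)$ as a single root $\partial$.

A stable sandpile is \textbf{recurrent} if there is no nonempty set $F$ with $\eta(x)<\deg_F(x)$ for all $x\in F$. Here $\deg_F(x)$ is the number of neighbours of $x$ in $F$. The measure $\nu_L$ is uniform on recurrent sandpiles, it is preserved by adding a grain and stabilizing, and $\E_{\nu_L}u(x)=g_L(o,x)$ \cite{Dhar}.

A \textbf{wave} consists of toppling $o$ once and then stabilizing all other vertices. No vertex topples twice in a wave, so $u(x)\le N$. Every wave but the last contains all neighbours of $o$. In $V(L)$ we have $N\le L+1$, by the least action principle \cite{FLP} applied to the function $L+1-|x_1|$. Let $W_j$ be the set toppled in the $j$-th wave, and let $1+h_j$ be the number of steps that this wave takes under parallel updates. The burning bijection for waves \cite{IKP,JR} gives, for every set $\mathcal A$,
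\begin{equation}\label{e:wave}
\E_{\nu_L}\#\{j\le N:(W_j,h_j)\in\mathcal A\}=g_L(o,o)\,\mu_{L,o}\big((\frT_o,\mathrm{height}(\frT_o))\in\mathcal A\big).
\end{equation}
Here $g_L(o,o)$ is the ratio of the numbers of forests on $V(L)\setminus\{o\}$ and on $V(L)$.

We also use burning in two phases \cite{MD,JW,GJ}. Fix $Q\subset V(L)$. A site burns once its height is at least its number of unburnt neighbours. In the first phase, the sites of $Q$ may not burn. Let $U_0$ be the set left unburnt. The second phase is
\begin{equation}\label{e:burn}
U_{t+1}=\{x\in U_t:\eta(x)<\deg_{U_t}(x)\},\qquad t\ge0.
\end{equation}
There is a bijection from recurrent sandpiles to forests on $V(L)$ under which $U_0=\bigcup_{v\in Q}\past(v)$, and $x\in U_0$ burns at the step equal to the number of sites of $U_0$ on its branch. Given $U_0$, the law of $\eta|_{U_0}$ does not depend on $L$.

We know that $\nu(R>r)\le Cr^{-1/6}$ \cite[Theorem 1.2]{BHJ}. In particular the avalanche is finite, so its law under $\nu_L$ converges in total variation to its law under $\nu$. We need the following crude form of a result of Gamlin and Járai \cite{GJ}.

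\begin{lem}\label{lem:rate}
If $r$ is large and $L\ge r^{73}$, the laws of $\eta|_{B(r)}$ under $\nu_L$ and $\nu$ are within $C/r$ in total variation.
\end{lem}

\begin{proof}
Take $Q=B(r)$ and $r'=r^{24}$. In the uniform spanning tree of $\Z^3$, the past of a vertex has diameter above $t$ with probability at most $Ct^{-1/6}$ \cite{LMS}. So the past of $Q$ lies in $B(r')$ except with probability $C/r$. On the edges of $B(r'+2)$, the infinite tree stochastically dominates $\mu_L$ \cite[Chapter 10]{LP}. The edge probabilities are effective resistances, and differ by $O(1/L)$. Hence the two trees can be coupled to agree there except with probability $C(r')^3/L\le C/r$. The laws of $U_0$ for any two values $L\ge r^{73}$ are therefore within $C/r$.
\end{proof}

\subsection{Random walk estimates and Wilson's algorithm}

We use three standard facts about simple random walk in $\Z^3$; see \cite{Law,LL}. Let $1\le\sigma\le\rho$.
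\begin{itemize}
\item[(R1)] Started within distance $2\sigma$ of a connected set of diameter at least $\sigma$, the walk hits that set before moving distance $10\sigma$ with probability at least $c/\log(2+\sigma)$.
\item[(R2)] The numbers of crossings of $B(x,2\rho)\setminus B(x,\rho)$ and of $B(x,4\rho)\setminus B(x,3\rho)$ exceed $t$ with probability at most $Ce^{-ct}$.
\item[(R3)] Except with probability $Ce^{-ct}$, the trace in $B(x,\rho)$ is covered by $t(\rho/\sigma)^2$ balls of radius $\sigma$ centred in $B(x,\rho)$.
\end{itemize}

Wilson's algorithm \cite{Wil96} builds a uniform forest by running walks from the sites in any order, stopping each on the roots or the current forest, and adding its loop-erasure. It works for any Markov chain, and then weights a forest by the product of its transition probabilities. The law of the collection of erased cycles does not depend on the order. The next lemma is a version of the net argument of \cite{Sch}.

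\begin{lem}\label{lem:net}
Let $1\le\rho\le|x|/10$ and $M\ge\rho+2$. There is a set of at most $C\log^{15}M$ points of $B(x,3\rho)$, called the \textbf{net} of $B(x,\rho)$, with the following property. Run Wilson's algorithm for $\mu_{L,o}$ from the net. Then a further walk from a point of $B(x,2\rho)$ moves distance $\rho/2$ without being stopped with probability at most $C\exp(-c\log^4M)$.
\end{lem}

\begin{proof}
Take $\sigma\Z^3\cap B(x,3\rho)$, where $\sigma=\max\{1,\lfloor\rho/\log^5M\rfloor\}$. The case $\sigma=1$ is trivial. Each net point is joined within the current forest and the roots to $o$ or to infinity. The walk must make $c\log^5M$ moves of size $10\sigma$, and (R1) applies to each.
\end{proof}

The \textbf{conductance} $\cC(A,A')$ of two disjoint sets is the infimum of the Dirichlet energies of functions equal to $1$ on $A$ and $0$ on $A'$. It is symmetric, and it is increasing and subadditive in each argument. If $A'$ has finite complement, then
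\begin{equation}\label{e:cond}
\cC(A,A')=\sum_{z\in A}\sum_{w\sim z}\prob_w(\text{the walk hits $A'$ before $A$}).
\end{equation}

\begin{lem}\label{lem:whitney}
Let $1\le\rho\le L$. Suppose each point of $K\cap B(x,5\rho)$ lies in a connected subset of $K$ of diameter at least $\rho$. Let $\Gamma$ be the set of points of $B(x,2\rho)$ visited by a simple random walk before it hits $K$. Then $\cC(\Gamma,K)\le C\rho\log^3L$ w.o.p.
\end{lem}

\begin{proof}
For a power of two $\sigma\le\rho$, let $\Gamma_\sigma$ consist of the points of $\Gamma$ whose distance from $K$ is in $[\sigma,2\sigma)$. By (R1), w.o.p.\ $\Gamma_\sigma$ is covered by $\log^3L$ balls of radius $10\sigma$. It is then covered by $C\log^3L$ balls of radius $\sigma/4$ centred in $\Gamma_\sigma$, each with conductance at most $C\sigma$ to $K$. The remaining points are at distance at least $\rho$ from $K$, and contribute at most $C\rho$. Sum over $\sigma$.
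\end{proof}

\subsection{Loop-erased random walk}

The following two results are used only in Section \ref{sec:duration}. Let $\Lambda$ be the loop-erasure of an infinite simple random walk from $x$, and let $M_r$ be its number of steps before it first leaves $B(x,r)$. Shiraishi \cite{Shi} proved that $\E M_r=r^{\beta+o(1)}$, with stretched exponential bounds on both tails of $M_r/\E M_r$. Thus, for all $\varepsilon,A>0$,
\begin{equation}\label{e:length}
\prob(r^{\beta-\varepsilon}\le M_r\le r^{\beta+\varepsilon})\ge1-Cr^{-A}.
\end{equation}
Sapozhnikov and Shiraishi \cite[Lemma 3.3]{SS} proved that for each $A$ there is $a>0$ such that, for $1<\rho<r$, with probability at least $1-C(\rho/r)^A$,
\begin{equation}\label{e:hit}
\max_{w\in B(x,\rho)}\prob_w\big(\text{the walk leaves $B(x,r)$ without hitting $\Lambda$}\big)\le(\rho/r)^a.
\end{equation}

\section{A comparison inequality for toppling numbers}\label{sec:compare}

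In this section the graph is an arbitrary finite connected graph with two roots $o,\partial$. Its other vertices are called sites.

\subsection{Sandpiles on networks}

A \textbf{network} $\cN$ gives each site $z$ a nonempty list $S(z)$ of neighbours, its \textbf{successors}, counted with edge multiplicity. In the \textbf{full} network all neighbours are successors. A \textbf{route} is a path that always steps to a successor. The network is \textbf{proper} if every site has a route to a root. The \textbf{$\cN$-walk} steps to a uniform successor until it reaches a root. A forest of $\cN$ is one in which all parents are successors. Put
\[
\cL f(z)=\sum_{w\in S(z)}\big(f(w)-f(z)\big).
\]
An integer function $\theta$ on the sites is \textbf{stable} if $\theta(z)<|S(z)|$ for all $z$. A nonempty set $F$ is \textbf{forbidden} if $\theta(z)<|S(z)\cap F|$ for all $z\in F$. We call $\theta$ \textbf{recurrent} if it is stable and has no forbidden set. Given integer values at the roots, a \textbf{supersolution} for $\theta$ is an integer function $f$ with these values such that $\theta+\cL f$ is stable. The next lemma is a form of the least action principle \cite{FLP,HLMPPW}.

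\begin{lem}\label{lem:least}
In a proper network, with any number of roots, there is a least supersolution. It is the only supersolution $f$ for which $\theta+\cL f$ is recurrent. In any network, the number of recurrent configurations equals the number of forests.
\end{lem}

\begin{proof}
Let $h\ge0$ solve $\cL h=-1$ and vanish at the roots. Adding a suitable multiple of $h$ to any integer function with the given root values produces a supersolution. By the maximum principle, supersolutions are bounded below. The minimum of two supersolutions is a supersolution, so there is a least one, $f_*$.

If $F$ were forbidden for $\theta+\cL f_*$, then $f_*-\one_F$ would be a supersolution. Conversely, if $f\ne f_*$ is a supersolution, the set where $f-f_*$ is maximal is forbidden for $\theta+\cL f$.

So each class modulo the image of $\cL$ (with zero root values) contains exactly one recurrent configuration. Their number is $|\det\cL|$, which counts forests by the matrix-tree theorem. In an improper network, the sites with no route to a root form a forbidden set for every stable $\theta$, and both numbers vanish.
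\end{proof}

For recurrent $\theta$ and $k\ge0$, let $u_k$ be the least supersolution with $u_k(o)=k$ and $u_k(\partial)=0$. Least supersolutions increase with the root values, and adding a constant to all root values adds it to the solution. Hence $0\le u_k\le k$. In the full network, $u_k$ counts the topplings in $k$ successive waves.

\subsection{The comparison}

Given a set of sites $Z$ and a forest $\frF$, let $\cN(\frF,Z)$ be the network in which sites of $Z$ keep all their successors, and every other site has its parent as its only successor. Let $\E_\cN$ denote the average over recurrent configurations of $\cN$.

\begin{thm}\label{thm:compare}
Let $\frF$ be a uniform forest. For every set $Z$, site $y$, integer $k\ge0$ and convex function $\varphi$,
\[
\E_{\mathrm{full}}\,\varphi(u_k(y))\le\E\big[\E_{\cN(\frF,Z)}\,\varphi(u_k(y))\big].
\]
\end{thm}

For linear $\varphi$ there is equality, and this is a martingale identity of the kind used by Morris \cite{Mor}.

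\begin{proof}
Fix a proper network and a site $v$. For a nonempty sublist $S$ of $S(v)$, replace the successors of $v$ by $S$, and let $\Phi(S)$ be the \emph{sum} of $\varphi(u_k(y))$ over the recurrent configurations of the resulting network. It suffices to prove
\begin{equation}\label{e:split}
\Phi(S(v))\le\sum_{w\in S(v)}\Phi(\{w\}).
\end{equation}
Indeed, we can apply this at each site outside $Z$ in turn, and then use the count in Lemma \ref{lem:least}.

Make $v$ a third root, and let $\xi$ range over the recurrent configurations of this network. Let $u_{i,j}$ be the least supersolution for $\xi$ with values $i,j,0$ at $o,v,\partial$. Then $u_{0,0}=0$ and $u_{i,j}\le u_{i,j+1}\le u_{i,j}+1$. Define
\[
H_S(i,j)=\sum_{w\in S}\big(j-u_{i,j}(w)\big),\qquad c(a,b)=\varphi\big(u_{k,b}(y)-u_{0,a}(y)\big).
\]
The function $H_S$ is nonincreasing in $i$ and nondecreasing in $j$, and $H_S(k,j)\ge0$ for $j\ge k$. Since $\varphi$ is convex,
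\[
\kappa(i,j):=c(i,j+1)-c(i,j)-c(i+1,j+1)+c(i+1,j)\ge0.
\]
We claim that
\begin{equation}\label{e:formula}
\Phi(S)=\sum_\xi\Big[-c(0,0)H_S(0,-1)-\big(c(0,1)-c(0,0)\big)H_S(k,0)+\sum_{j\ge1}\kappa(0,j)\big(-H_S(k,j)\big)_+\Big].
\end{equation}
This implies \eqref{e:split}, because $H_S$ is additive in $S$ and the positive part is subadditive.

Suppose first that the network with list $S$ is improper. Then no route from $S$ reaches $o$ or $\partial$ before $v$. By Lemma \ref{lem:least}, $u_{i,j}=j$ along all these routes. So $H_S=0$, and both sides of \eqref{e:formula} vanish.

Now suppose it is proper. Extend $\xi$ by the value $m+|S|-1$ at $v$, where $m\in\Z$. There is a supersolution with values $i,j,0$ at $o,v,\partial$ if and only if $H_S(i,j)\ge m$, and then $u_{i,j}$ is the smallest such. Put
\[
a(m)=\min\{j:H_S(0,j)\ge m\},\qquad b(m)=\min\{j:H_S(k,j)\ge m\}.
\]
These are finite by Lemma \ref{lem:least}, and $a(m)\le b(m)$. The extension is recurrent exactly when $a(m)=0$, and in that case $u_k=u_{k,b(m)}$. Every recurrent configuration is such an extension. Therefore
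\[
\Phi(S)=\sum_\xi\sum_{m:\,a(m)=0}c\big(a(m),b(m)\big).
\]
For $a\le b$ we have the telescoping identity
\begin{equation}\label{e:tele}
c(a,b)=c(a,a)+\sum_{a\le i<b}\big(c(i,i+1)-c(i,i)\big)+\sum_{a\le i<j<b}\kappa(i,j).
\end{equation}
The map $\xi\mapsto\xi+\cL u_{0,1}$ permutes the recurrent configurations, and replaces $u_{i,j}$ by $u_{i,j+1}-u_{0,1}$. It therefore shifts both arguments of $c$ and $\kappa$ by one, and shifts $a$ and $b$ accordingly after a relabelling of $m$. Apply its $i$-th power to the terms of \eqref{e:tele} with index $i$. This trades the conditions $a(m)=0$, $i\ge0$ for $a(m)\le0$, $i=0$. Finally, the number of $m$ with $a(m)=0$ is $-H_S(0,-1)$, and for $j\ge0$ the number with $a(m)\le0$ and $b(m)>j$ is $(-H_S(k,j))_+$. Since $H_S(k,0)\le0$, this gives \eqref{e:formula}.
\end{proof}

\subsection{Forks}

A site $z$ of a proper network is a \textbf{fork} if no vertex other than $z$ lies on all routes from $z$ to $\{o,\partial\}$. For any vertex $w$, consider the vertices common to all routes from $w$ to the roots, and let $w^*$ be the last of them along one self-avoiding such route. Then $w^*$ is a fork or a root, and no site reached from $w$ before $w^*$ is a fork. So $w^*$ is the first fork or root on \emph{every} route from $w$ to the roots.

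\begin{lem}\label{lem:harmonic}
For every recurrent $\theta$ we have $|\cL u_k(z)|<|S(z)|$, and $\cL u_k(z)=0$ unless $z$ is a fork.
\end{lem}

\begin{proof}
Both $\theta$ and $\theta'=\theta+\cL u_k$ are recurrent, so their values at $z$ lie in $[0,|S(z)|-1]$. Suppose that $v\ne z$ lies on all routes from $z$ to the roots. Let $D$ be the set of vertices reached from $z$ before $v$. It contains no root, and all its successors lie in $D\cup\{v\}$. If $\max_Du_k>u_k(v)$, the set of maximizers is forbidden for $\theta'$. If $\min_Du_k<u_k(v)$, the set of minimizers is forbidden for $\theta$. So $u_k$ is constant on $D\cup\{v\}$.
\end{proof}

\section{Exit probabilities in a random network}\label{sec:exit}

Throughout Sections \ref{sec:exit}--\ref{sec:waves}, we fix a neighbour $y$ of $o$ and $0<\gamma<1/100$, and take $L$ large. We \textbf{mark} each $z\ne o$ independently with probability
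\[
\zeta(z)=\min\{1,L^\gamma/|z|\},
\]
and let $Z$ be the set of marked sites. In this section we show that these marks suffice to preserve exit probabilities from $y$.

We use Sabot's time reversal lemma \cite{Sab}. Give the edges of a finite strongly connected directed graph positive weights $\alpha_e$, with equal incoming and outgoing totals at each vertex. Let $\omega$ be a transition matrix whose rows are independent Dirichlet vectors with parameters $\alpha_e$. Then the time reversal $\check\omega$ has independent Dirichlet rows, with the same parameters on the reversed edges. Parallel edges are allowed, as one sees by subdividing them.

\begin{lem}\label{lem:exit}
Let $D\subset V(L)\setminus\{o\}$ be connected and contain $y$, and let $b\in\Z^3\setminus D$. Let $\frF$ be a uniform forest on $D$, independent of $Z$, and let $\cN=\cN(\frF,Z)$. Let $p$ and $p_\cN$ be the probabilities that simple random walk and the $\cN$-walk, started at $y$, exit $D$ at $b$. For each fixed $\varepsilon>0$, we have $p_\cN\le p+\varepsilon$ w.o.p., uniformly in $D$ and $b$.
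\end{lem}

\begin{proof}
Put $s=\log^2L$ and $\tau=e^{-s}$. Give each of the six edges out of $z\in D$ the weight $\alpha_z=s\,g_D(y,z)$, and let $P_\alpha$ be the corresponding law of Dirichlet rows. Given $\frF$, sample independent Dirichlet rows $\omega(z,\cdot)$ with these parameters, except that the parameter of the edge to the parent $\frF(z)$ is increased by one. The joint law of $(\frF,\omega)$ is proportional to
\[
\prod_{z\in D}\omega(z,\frF(z))\,P_\alpha(d\omega).
\]
So $\omega$ has density proportional to $\det(I-\omega|_D)$ with respect to $P_\alpha$. Let $E$ be the event that the branch of $y$ ends at $b$. By Wilson's algorithm, $\prob(E\,|\,\cN)=p_\cN$, and $\prob(E\,|\,\omega)$ is the probability $p_\omega$ that the $\omega$-walk from $y$ exits at $b$.

We first find the law of $p_\omega$. Direct all edges leaving $D$ to a new vertex $*$, and add an edge from $*$ to $y$ of weight $s$. The equation for $g_D$ says that the weights are balanced at every vertex. The exit distribution of the $\omega$-walk from $y$ is the row of $\check\omega$ at $*$. On the other hand, $\det(I-\omega|_D)=\det(I-\check\omega|_D)$ depends only on the other rows of $\check\omega$. By Sabot's lemma, the exit distribution is Dirichlet also under the weighted law. Thus $p_\omega$ has the $\mathrm{Beta}(sp,s(1-p))$ law, and Chernoff bounds for Gamma variables give
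\begin{equation}\label{e:beta}
\prob(p_\omega>p+\varepsilon/2)\le Ce^{-cs}.
\end{equation}

Next we recover $\cN$ from $\omega$. Let $Z_0=\{z:\max_w\omega(z,w)<1-\tau\}$. By symmetry among the six edges, the events $\{z\in Z_0\}$ are independent of each other and of $\frF$. Also
\[
\prob(z\in Z_0)\le\prob\big(\mathrm{Beta}(5\alpha_z,1)>\tau\big)=1-\tau^{5\alpha_z}\le\min\{1,5s\alpha_z\}\le\zeta(z).
\]
We may therefore construct $Z$ by adding independent marks to $Z_0$. Define $\cN'$ like $\cN$, but with the parent of each $z\notin Z$ replaced by the maximizer of $\omega(z,\cdot)$. Since $\prob(\omega(z,\frF(z))\le\tau)\le6\tau$, we have $\prob(\cN\ne\cN')\le\delta:=6\tau|D|$. Let $\mathcal B$ be the set of networks whose exit probability exceeds $p+\varepsilon$. As $\cN'$ is a function of $\omega$ and the added marks,
\begin{align*}
(p+\varepsilon)\,\prob(\cN\in\mathcal B)&\le\prob(E,\,\cN\in\mathcal B)\le\E[p_\omega;\,\cN'\in\mathcal B]+\delta\\
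&\le(p+\varepsilon/2)\,\prob(\cN\in\mathcal B)+\prob(p_\omega>p+\varepsilon/2)+2\delta.
\end{align*}
The lemma follows from \eqref{e:beta}.
\end{proof}

\section{Bounds on the number of forks}\label{sec:forks}

From now on $\frF$ has law $\mu_{L,o}$ and $\cN=\cN(\frF,Z)$. A site is \textbf{reachable} if there is a route from $y$ to it. Every fork is marked. In this section we prove that reachable forks are sparse.

\begin{prop}\label{prop:forks}
Fix $n\ge2$. With probability at least $1-CL^{9-\gamma n}$, for every $x\in V(L)$ with $|x|\ge L^{4\gamma}$, the ball $B(x,\lfloor L^{-3\gamma}|x|\rfloor)$ contains fewer than $n$ reachable forks.
\end{prop}

\subsection{Estimates for the forest}

For a site $z$, consider the seven branches from $z$ and its neighbours. Let $C(z)$ be the set of sites that lie on some but not all of them. Note that $z\in C(z)$. The \textbf{size} of $z$ is $1+\max_{v\in C(z)}|v-z|$.

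\begin{lem}\label{lem:forest}
Let $\lambda=L^{\gamma/4}$. The following hold w.o.p., for all $x\in V(L)$, all integers $1\le\rho\le|x|/100$, and all branches $P$.\\
(i) The sites of $B(x,\rho)$ whose past contains a site at distance at least $\rho$ from them lie on at most $\lambda$ branches.\\
(ii) For each site $v$, at most $\lambda\rho$ sites $z\in P\cap B(x,\rho)$ have $v\in C(z)$.\\
(iii) For each $\sigma>0$, at most $\lambda\rho\max\{1,\rho/\sigma\}$ sites of $P\cap B(x,\rho)$ have size at least $\sigma$.
\end{lem}

\begin{proof}
There are polynomially many choices of $x,\rho,v$ and the starting point of $P$, so we may fix them. We use Lemma \ref{lem:net} with $M=L$.

(i) The past of such a site contains a point at distance between $\rho/2$ and $\rho$ from it. W.o.p.\ the branch of every such point joins a branch from the net before it has moved distance $\rho/2$. So the site lies on a branch from the net.

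(ii) We prove this for $\rho\le|x|/10$, with any fixed positive power of $L$ in place of $\lambda$. Colour $\past(v)$ red and all other vertices blue. It is enough to bound the number $X$ of edges $(z,w)$ with $z\in P\cap B(x,\rho)$ whose ends have different colours. As in \cite{BR}, the conditional mean of such a count is controlled by a conductance.

Fix $m$, and write $\E X^m$ as a sum over edges $(z_1,w_1),\dots,(z_m,w_m)$. For each term, run Wilson's algorithm from $v$, then from the starting point of $P$, and then from $w_1,\dots,w_m$. After the first walk only $v$ is red. Each later path takes the colour of the vertex it hits. By Lemma \ref{lem:whitney}, w.o.p.\ the part of each later path in $B(x,2\rho)$ has conductance at most $C\rho\log^3L$ to the roots and the earlier paths. As long as this holds, subadditivity shows that the known red and blue vertices in $B(x,2\rho)$ have conductance at most $C\rho\log^3L$ to each other. Also $\cC(B(x,\rho),B(x,2\rho)^c)\le C\rho$. By \eqref{e:cond}, the sum over the next edge of the conditional probability that it is counted is then at most $C\rho\log^3L$. Hence $\E X^m\le(C\rho\log^3L)^m+o(1)$, and Markov's inequality with $m$ large proves the claim.

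(iii) For $\sigma<10$ this follows from (R3). Otherwise let $\rho'=\min\{\rho,\lfloor\sigma/10\rfloor\}$. By (R3), w.o.p.\ $P\cap B(x,\rho)$ is covered by $(\rho/\rho')^2\log^2L$ balls $B(x',\rho')$. For one such ball, consider the branches from its net, and the points at which they complete an outward crossing of $B(x',4\rho')\setminus B(x',3\rho')$. By (R2), w.o.p.\ there are at most $C\log^{17}L$ such points.

If $z\in B(x',\rho')$ has size at least $10\rho'$, then one of its seven branches leaves $B(x',4\rho')$ while still in $C(z)$. W.o.p.\ this branch has joined a branch from the net inside $B(x',3\rho')$. So $C(z)$ contains one of the points just counted. Apply (ii) to each of these points, and sum over the balls.
\end{proof}

\subsection{Proof of Proposition \ref{prop:forks}}

Fix a forest satisfying Lemma \ref{lem:forest}. Fix $x$, and put $\ell=\lfloor L^{-3\gamma}|x|\rfloor$. Call a site \textbf{wide} if its size exceeds $\ell$. Suppose that $B(x,\ell)$ contains $n$ reachable forks. We extract a set of marked sites that witnesses this, and then count the possible witnesses.

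\medskip\noindent\emph{Step 1: chains.} A \textbf{chain} is a sequence $z_0,z_1,\dots$ of distinct marked sites such that $z_{i+1}\in C(z_i)$, and only the last site may be wide. If $z_0$ is reachable, so is the whole chain. We claim that every fork $z_0\in B(x,\ell)$ starts a chain that has $n$ sites or ends at a wide site.

If not, let $\mathcal K$ be the set of sites on chains from $z_0$. These sites lie in $B(x,n\ell)$ and none is wide. For $z\in\mathcal K$, the seven branches have the same root, since otherwise $C(z)$ would contain a neighbour of $o$. So $z$ and its neighbours span a subtree of $\frF$, consisting of $C(z)$ and one vertex at its top. The union of these subtrees over $z\in\mathcal K$ is connected. Let $v$ be its top vertex, that is, the one nearest the root. The other vertices of the union form the set $D=\bigcup_{z\in\mathcal K}C(z)$. Every marked site of $D$ belongs to $\mathcal K$, so all successors of sites of $D$ lie in $D\cup\{v\}$. Thus all routes from $z_0$ to the roots pass through $v$, which is a contradiction.

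It follows that there are distinct, marked, reachable sites $v_1,\dots,v_n\in B(x,n\ell)$ such that
\begin{equation}\label{e:list}
\text{for each $i\ge2$, either $v_i$ is wide, or $v_j\in C(v_i)$ for some $j<i$.}
\end{equation}
Indeed, if one of the chains has $n$ sites, list it backwards. Otherwise list the chains of the $n$ forks one after another, each backwards, omit repetitions, and keep the first $n$ entries.

\medskip\noindent\emph{Step 2: feeders.} Let $\mathcal T$ be the set of sites in $B(x,4n\ell)$ whose past contains a site at distance at least $\ell$ from them. Let $z\in B(x,4n\ell)\setminus\mathcal T$ be reachable. On a shortest route from $y$ to $z$, let $f(z)$ be the site just before the first entry to $\past(z)$. This exists because $|y-z|>\ell$. The step out of $f(z)$ does not go to its parent, so $f(z)$ is marked. Moreover,
\[
z\in C(f(z)),\qquad|z-f(z)|\le\ell+1,
\]
and $f(z)$ has a shorter route from $y$ than $z$ has. We call $f(z)$ the \textbf{feeder} of $z$.

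Iterate $f$ from each $v_i$ until the sequence reaches $\mathcal T$ or has $n$ sites. If some sequence has $n$ sites, that sequence is our witness. Otherwise the witness is the union of the sequences. In either case it has $m$ distinct marked sites, where $n\le m\le n^2$, and it is arranged into rooted trees by $f$. Call a site of the witness a \textbf{leaf} if it feeds no other. In the second case all leaves are among the $v_i$, and the top site of each tree is in $\mathcal T$.

\medskip\noindent\emph{Step 3: counting.} Fix the shape of these trees, the places of the $v_i$ in them, and the alternatives in \eqref{e:list}. There are at most $C$ choices. For each non-leaf $z$, fix also $\sigma(z)$, the least power of two that is at least the minimum of $\ell+1$ and the size of $z$. There are at most $(C\log L)^m$ choices. We have $\sigma(z)\le4\ell$, the size of $z$ is at least $\sigma(z)/2$, and the sites fed by $z$ lie on seven branches within $B(z,\sigma(z))$. By Lemma \ref{lem:forest}(i), $\mathcal T$ is covered by $C\lambda$ intersections of a branch with a ball of radius $\ell$. For a top site $z$ we accordingly read $\sigma(f(z))$ as $\ell$.

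Place the non-leaves first, each after its feeder. Then place the leaves, in the order of the list. By Lemma \ref{lem:forest}(iii), a non-leaf $z$ has at most
\[
C\lambda^2\,\sigma(f(z))\,\ell/\sigma(z)
\]
possible positions. By \eqref{e:list} and Lemma \ref{lem:forest}(ii)--(iii), a leaf $z$ has at most $C\lambda^2\sigma(f(z))$. The exceptions are $v_1$, or the two ends of the sequence in the first case, and each of these costs an extra factor of at most $CL^3$. Every non-leaf feeds at least one site, so the denominators cancel in the product. The number of placements is at most $CL^6(C\lambda^2\ell)^m$.

Each site involved is marked with probability at most $2L^\gamma/|x|$, independently. Since $\lambda^2\ell L^\gamma/|x|\le L^{-3\gamma/2}$, a witness exists with probability at most $CL^{6-\gamma n}$. Summing over $x$ completes the proof. \qed

\section{Bounds on the number of waves}\label{sec:waves}

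\subsection{Removing traps}

Although there are few reachable forks, the $\cN$-walk might visit them very often. We show that this is cured by killing the walk at a bounded number of sites.

\begin{prop}\label{prop:traps}
Fix $n\ge2$. With probability at least $1-CL^{9-\gamma n}$, there is a set $K$ of fewer than $n$ sites, all outside $B(L^\gamma/2)$, such that the $\cN$-walk from $y$ makes on average at most $L^{34\gamma}$ visits to forks before it reaches $K$ or a root.
\end{prop}

Call a directed simple cycle, possibly of length two, \textbf{long} if its diameter is at least $L^{-5\gamma}$ times its distance from $o$, and \textbf{short} otherwise. For a network $\cN$, consider all choices of one successor for each site that produce no short cycle. Let $Y_\chi(\cN)$ be the sum of $\chi^{\#\text{cycles}}$ over these choices. This is a partition function of cycle-rooted forests, as in \cite{KK}, and $Y_0(\cN)$ is the number of forests.

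Order the sites of a proper network as $z_1,z_2,\dots$. Start the walk at $z_i$, and kill it at the roots and at $z_1,\dots,z_{i-1}$. Let $E_i$ be the event that it returns to $z_i$, and let $X_i$ be the number of long cycles erased chronologically from this excursion. Then
\begin{equation}\label{e:heap}
\frac{Y_\chi(\cN)}{Y_0(\cN)}=\prod_i\frac{1-\E[(1-\chi)^{X_i};E_i]}{1-\prob(E_i)},\qquad0\le\chi\le1.
\end{equation}
To see this, weight a cycle by the product of its transition probabilities, times $1-\chi$ if it is long. Let $P(K)$ be the sum, over families of disjoint cycles avoiding $K$, of the product of the negatives of their weights. By inclusion-exclusion, $Y_\chi(\cN)=P(\emptyset)\prod_z|S(z)|$. By Viennot's theorem on heaps of cycles \cite{Vie}, $P(K\cup\{z\})/P(K)$ is the sum, over closed walks from $z$ avoiding $K$, of the product of the weights of the erased cycles. Splitting a closed walk into excursions and telescoping gives \eqref{e:heap}.

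\begin{lem}\label{lem:cycles}
With $\chi=L^{-19\gamma}$, we have $\E[Y_\chi(\cN)/Y_0(\cN)]\le C$.
\end{lem}

\begin{proof}
Given $Z$, the network $\cN$ has probability $Y_0(\cN)/Y_0(\mathrm{full})$. So the expectation is at most $Y_\chi(\mathrm{full})/Y_0(\mathrm{full})$. Let $X$ be the number of long cycles erased in Wilson's algorithm for $\mu_{L,o}$. Given the output, the loops erased at the successive sites are independent closed walks, each avoiding the earlier sites. Hence \eqref{e:heap} gives $Y_0(\mathrm{full})/Y_\chi(\mathrm{full})=\E(1-\chi)^X$. It is enough to show that $X\le L^{19\gamma}$ w.o.p.

Starting the algorithm at a given site shows that w.o.p.\ at most $\log^2L$ erased cycles contain that site. This accounts for the cycles meeting $B(L^{6\gamma})$. Cover the rest of $V(L)$ by $CL^{15\gamma}\log L$ balls $B(x,\rho)$, with $\rho=\lfloor L^{-5\gamma}|x|/20\rfloor$. Every remaining long cycle meets one of these balls and leaves $B(x,4\rho)$.

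For a given ball, start the algorithm with its net. By Lemma \ref{lem:net}, w.o.p.\ no later walk erases such a cycle. Erasing such a cycle from a path lowers its number of crossings of one of the two annuli in (R2), and no erasure raises either number. So w.o.p.\ the walks from the net erase at most $C\log^{17}L$ of these cycles. Summing over the balls proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:traps}]
Let $K$ be a set of sites and $z\notin K$. For the $\cN$-walk from $z$ killed on $K$, let $e_K(z)$ be the probability of no return to $z$. Let $b_K(z)$ be the probability of a return along an excursion from which a long cycle is erased. Starting from $K=\emptyset$, add sites with $b_K(z)\ge L^{20\gamma}e_K(z)$ one at a time, for as long as possible.

Put these sites first in \eqref{e:heap}. Each contributes a factor of at least $L^\gamma$, and all factors are at least one. By Lemma \ref{lem:cycles}, the procedure stops with $|K|<n$ except with probability $CL^{-\gamma n}$. All sites of $B(L^\gamma)$ are marked. So from $z\in B(L^\gamma/2)$ the unkilled walk hits $o$ before returning with probability at least $cL^{-\gamma}$, and such a site is never added.

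Assume also the event of Proposition \ref{prop:forks}. We claim that every reachable fork $z\notin K$ satisfies
\begin{equation}\label{e:escape}
e_K(z)+b_K(z)\ge6^{-n}.
\end{equation}
If $|z|<L^{4\gamma}$, every cycle through $z$ is long, and the sum is one. Otherwise, consider an excursion from $z$ whose erased cycles are all short. Under the map $w\mapsto w^*$, a cycle with no fork goes to a single point, and any other cycle goes to its set of forks. The cycles form a connected family. Hence any two forks of the excursion are joined by a sequence of forks in which consecutive ones share a short cycle. If the excursion contained $n$ forks, then $n$ of them would lie within distance $2nL^{-5\gamma}|z|$ of $z$, contrary to Proposition \ref{prop:forks}.

On the other hand, with probability at least $6^{-n}$ the walk steps to the parent at each of its first $n$ visits to forks. It then visits the forks on the branch of $z$ in order. So it is killed or sees $n$ distinct forks before it returns. This proves \eqref{e:escape}.

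Since $b_K(z)<L^{20\gamma}e_K(z)$, the expected number of visits to $z$ is at most $1/e_K(z)\le6^n(1+L^{20\gamma})$. By Proposition \ref{prop:forks}, the number of reachable forks is at most $CL^{12\gamma}+CL^{9\gamma}\log L$. Multiplying these bounds completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:waves}}

We first show that, for all $\delta,A>0$,
\begin{equation}\label{e:finite}
\nu_L(N>L^\delta)\le CL^{-A}.
\end{equation}
Take $36\gamma<\delta$, $k=\lceil L^{35\gamma}\rceil$ and $n>(A+9)/\gamma$. If $N>k$, the first $k$ waves all contain $y$. So $u_k(y)=k$ for the restriction of $\eta$ to $V(L)\setminus\{o\}$. This restriction is recurrent, and its law is at most $6g_L(o,o)\le C$ times the uniform law. Theorem \ref{thm:compare}, with $\varphi(t)=(t-k+1)_+$, gives
\begin{equation}\label{e:reduce}
\nu_L(N>k)\le C\,\prob\big(u_k(y)=k\text{ for some recurrent configuration of }\cN\big).
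\end{equation}

Simple random walk from $y$ hits $o$ with probability $1-c_0<1$. By Lemma \ref{lem:exit}, w.o.p.\ the $\cN$-walk from $y$ ends at $o$ with probability at most $1-3c_0/4$. Next let $|z|>L^\gamma/2$. Forgetting the parent of $z$ turns $\frF$ into a forest on $V(L)\setminus\{o,z\}$, whose law is at most $6g_L(z,z)\le C$ times the uniform law. Apply Lemma \ref{lem:exit} to this domain with $b=z$, so that $p\le CL^{-\gamma}$. It follows that w.o.p.\ every such $z$ is hit by the $\cN$-walk with probability at most $c_0/(4n)$.

Assume these events and that of Proposition \ref{prop:traps}. Stop the $\cN$-walk from $y$ on reaching $K$ or a root. By Lemma \ref{lem:harmonic}, the value of $u_k$ along the walk has drift at most one at forks, and no drift elsewhere. Since $0\le u_k\le k$, optional stopping gives
\[
u_k(y)\le k\,(1-3c_0/4+c_0/4)+L^{34\gamma}<k
\]
for every recurrent configuration. Together with \eqref{e:reduce}, this proves \eqref{e:finite}.

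It remains to make the bound uniform in $L$. Fix an integer $A\ge1$. For a large integer $k$, put $r=k^{6A}$ and $L_0=(2r)^{73}$. If $L<k-1$, then $N\le k$. If $k-1\le L\le L_0$, then \eqref{e:finite} with small $\delta$ gives $\nu_L(N>k)\le Ck^{-A}$. The event $\{N>k\}\cup\{R>r\}$ depends only on $\eta|_{B(2r)}$. So for $L\ge L_0$, Lemma \ref{lem:rate} gives
\[
\nu_L(N>k)\le\nu_{L_0}(N>k)+Cr^{-1/6}\le Ck^{-A},
\]
and the same bound holds for $\nu$. As $A$ is arbitrary, the theorem follows. \qed

\section{Bounds on the duration and the size}\label{sec:duration}

\subsection{Parallel updates}

Under parallel updates, later waves overlap with earlier ones and can speed them up. For the lower bound on $T$ we therefore use the final configuration $\eta'$, rather than a single wave.

\begin{lem}\label{lem:time}
Let $\eta$ be recurrent on $V(L)$.\\
(i) We have $T\le\sum_{j\le N}(1+h_j)$.\\
(ii) Suppose that $Q\subset\av$, and burn $\eta'$ in two phases using $Q$. Then $T$ is at least the number of steps in the second phase.
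\end{lem}

\begin{proof}
Heights never exceed $11$ during the avalanche. So the toppling numbers after $t$ steps are $\Psi^t(0)$, where $\Psi$ is the increasing map
\[
\Psi f(x)=\Big\lfloor\frac16\Big(\eta(x)+\one_{x=o}+\sum_{w\sim x}f(w)\Big)\Big\rfloor.
\]
Thus $T$ is the least $t$ with $\Psi^t(0)=u$. If $u^{(j)}$ counts the topplings in the first $j$ waves, then $\Psi^{1+h_j}(u^{(j-1)})\ge u^{(j)}$. This proves (i).

For (ii), let $U_t$ be the sets \eqref{e:burn} for $\eta'$, and put $F=U_0\setminus\av$. A site $x\in F$ is not in $Q$ and did not burn in the first phase, so $\eta'(x)<\deg_{U_0}(x)$. It did not topple, so
\[
\eta(x)\le\eta'(x)-\deg_{\av}(x)<\deg_F(x).
\]
As $\eta$ is recurrent, $F$ is empty. Hence $0\le u-\one_{U_0}$. Moreover,
\[
\Psi(u-\one_{U_t})(x)=u(x)+\big\lfloor(\eta'(x)-\deg_{U_t}(x))/6\big\rfloor\le u(x)-\one_{U_{t+1}}(x).
\]
By induction $\Psi^t(0)\le u-\one_{U_t}$, so $U_T$ is empty.
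\end{proof}

\subsection{Estimates for a single wave}

The following bounds are close to results of \cite{LLS}. We include the short proofs.

\begin{lem}\label{lem:single}
Fix $0<\delta<1/2$.\\
(i) For all $L$, we have $\mu_{L,o}(\frT_o\not\subset B(r))\le Cr^{-1}\log^{15}r$.\\
(ii) For $L\ge3r$, the probability that $\frT_o$ leaves $B(r)$ but contains no ball $B(x,r^{1-\delta})$ with $|x|\le2r$ is at most $Cr^{-1-c}$.\\
(iii) For every $A$, we have $\limsup_{L\to\infty}\mu_{L,o}\big(\frT_o\subset B(r),\,\mathrm{height}(\frT_o)>r^{\beta+\delta}\big)\le Cr^{-A}$.
\end{lem}

\begin{proof}
We may take $r$ large, and we use Lemma \ref{lem:net} with $M=r$.

(i) Cover $B(r+1)\setminus B(r)$ by a bounded number of balls of radius $r/20$. Except with probability $Cr^{-2}$, if $\frT_o$ leaves $B(r)$ then it contains a point $x$ of one of their nets. There are at most $C\log^{15}r$ such points. Each has $r/2\le|x|\le2r$, and lies in $\frT_o$ with probability at most $C/r$.

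(ii) Fix one of these points $x$, put $\rho=r^{1-\delta}$, and start Wilson's algorithm at $x$. If the walk hits $o$, continue it for ever. With probability at least $c$ it never returns to $B(x,r/4)$. In that case the part of its infinite loop-erasure in this ball is contained in the branch of $x$. Apply \eqref{e:hit} with radii $3\rho$ and $r/8$, and with $A=2/\delta$. Outside an event of probability $Cr^{-2}$, if $x\in\frT_o$ then each point of $B(x,3\rho)$ has conditional probability at most $Cr^{-a\delta}$ of lying outside $\frT_o$. Taking a union bound over the net of $B(x,\rho)$, we get
\[
\mu_{L,o}\big(x\in\frT_o,\ B(x,\rho)\not\subset\frT_o\big)\le Cr^{-1-a\delta}\log^{15}r+Cr^{-2}.
\]
Now sum over $x$.

(iii) Join $\frT_o$ to the other component by an edge. This produces a spanning tree, and each spanning tree arises from at most $Cr^3$ such forests. The tree contains a path in $B(r)$ with more than $r^{\beta+\delta}$ steps. So the branch of some $x\in B(r)$ takes at least $r^{\beta+\delta}/2$ steps before leaving $B(x,2r)$. Let $L\to\infty$ and apply \eqref{e:length}.
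\end{proof}

\subsection{Proofs of Theorems \ref{thm:duration} and \ref{thm:space}}

\begin{proof}[Proof of Theorem \ref{thm:space}(i) and of the radius estimate]
By Theorem \ref{thm:waves}, Dhar's formula passes to the limit, so $\E_\nu u(x)\asymp|x|^{-1}$. Since $u(x)\le N$, for every $k\ge1$ we have
\[
\frac{\E_\nu u(x)-\E_\nu[N;N>k]}{k}\le\E_\nu[u(x)^q;\,x\in\av]\le k^q\,\E_\nu u(x)+\E_\nu[N^q;N>k].
\]
Taking $k=|x|^\delta$ with $\delta$ arbitrarily small proves (i). This also gives the lower bound in
\begin{equation}\label{e:radius}
\nu(R>r)=r^{-1+o(1)}.
\end{equation}
The upper bound follows from \eqref{e:wave} and Lemma \ref{lem:single}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:duration} and Theorem \ref{thm:space}(ii)]
Fix a small $\delta>0$. Theorem \ref{thm:waves}, Lemma \ref{lem:time}(i), \eqref{e:wave} and Lemma \ref{lem:single}(iii) show that, for every $A$,
\begin{equation}\label{e:upper}
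\nu\big(R\le r,\text{ and }T>r^{\beta+2\delta}\text{ or }S>r^{3+\delta}\big)\le Cr^{-A}.
\end{equation}

By \eqref{e:wave} and Lemma \ref{lem:single}(ii), outside an event of probability $Cr^{-1-c}$, an avalanche with $R>r$ contains a ball $Q=B(x,r^{1-\delta})$ with $|x|\le2r$. For each fixed $Q$, the configuration $\eta'$ has law $\nu_L$, so its two-phase burning produces a forest with law $\mu_L$. The second phase lasts at least as many steps as the branch of $x$ takes to leave $Q$. Let $L\to\infty$, use \eqref{e:length} for all $x\in B(2r)$, and apply Lemma \ref{lem:time}(ii). As $\beta<2$, this yields
\begin{equation}\label{e:lower}
\nu\big(R>r,\text{ and }T\le r^{\beta-3\delta}\text{ or }|\av|\le r^{3-4\delta}\big)\le Cr^{-1-c}.
\end{equation}

The tails of $T$, $|\av|$ and $S$ follow from \eqref{e:radius}--\eqref{e:lower}, because $\delta$ is arbitrary. For Theorem \ref{thm:duration}(ii), note that $\nu(R>r^{1+\delta}\,|\,R>r)\le r^{-\delta+o(1)}$. Then use \eqref{e:lower} at scale $r$ and \eqref{e:upper} at scale $r^{1+\delta}$.
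\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:space}(iii)]
We have $\E_{\nu_L}S\le CL^2$ and $S\le CNL^3$. By Theorem \ref{thm:waves}, for every $\delta>0$,
\[
\E_{\nu_L}S^q\le CL^2\,(L^{3+\delta})^{q-1}+o(1).
\]
For the lower bound, let $S'$ be the number of topplings outside $B(L/4)$. By Dhar's formula, $\E_{\nu_L}S'\ge cL^2$. By \eqref{e:wave} and Lemma \ref{lem:single}(i), $\nu_L(S'>0)\le L^{-1+o(1)}$. H\"older's inequality gives
\[
\E_{\nu_L}S^q\ge\frac{(\E_{\nu_L}S')^q}{\nu_L(S'>0)^{q-1}}\ge L^{3q-1-o(1)}.\qedhere
\]
\end{proof}

\end{document}
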